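\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{oss}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\spn}{span}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\begin{center}
{\Large \bf P-flags of cycles and a normal threefold\\[2pt] with only trivial vector bundles}
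\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

\begin{abstract}
We construct a normal proper complex threefold with isolated singularities on which every vector bundle is trivial. Hence the resolution property, which holds for all surfaces, fails for normal varieties already in dimension three. The same threefold has no complete curve in its smooth locus, and its Brauer group is smaller than its cohomological Brauer group. The proof locates second Chern characters in the incidence stratification of a $P$-flag contained in a Chow group, and then applies the Bogomolov inequality.
\end{abstract}

\vspace{0.5cm}

\section{Introduction}

Resolutions by vector bundles are a classical tool for studying coherent sheaves. A variety has the \emph{resolution property} if each of its coherent sheaves is a quotient of a vector bundle. This holds for quasi-projective varieties and for smooth ones, where sums of line bundles suffice. Totaro \cite{Totaro} asked whether it holds for all varieties. The answer is positive for normal surfaces, by Schr\"oer and Vezzosi \cite{SV}, and for all separated surfaces, by Gross \cite{Gross}. In any dimension the property holds outside a closed subset of codimension at least three, by Mathur and Schr\"oer \cite{MS}.

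Threefolds are thus the first case not covered by these results. Payne \cite{Payne} found complete toric threefolds without nontrivial equivariant bundles of rank at most three; see \cite{Cristancho} for recent work in this direction. On the other hand, Perling and Schr\"oer \cite{PS} constructed nontrivial bundles on every complete toric threefold and on many other proper schemes. They put forward, with some caution, the conjecture that every proper scheme of dimension $n$ carries bundles of rank $n$ with arbitrarily large top Chern number.

In this article we construct a normal proper threefold $X$ over $\C$, with isolated singularities, on which \emph{every vector bundle is trivial} (Definition \ref{def X} and Theorem \ref{main}). So Totaro's question has a negative answer for normal threefolds, and the conjecture of Perling and Schr\"oer fails for them (Corollary \ref{cor resolution}). By \cite{Gross}, the dimension cannot be lowered.

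A second consequence concerns Grothendieck's question whether every torsion class of $H^2_{\text{\'et}}(-,\Gm)$ comes from an Azumaya algebra. The answer is positive for separated normal surfaces \cite{SchBr}. The counterexample of \cite{EHKV} is not separated, and neither are the others known to the recent paper \cite{torsors}. We show that the answer is negative for $X$ (Corollary \ref{cor Brauer}).

The threefold is obtained from a very general complete intersection $Z$ by separating three surfaces of $Z$ and contracting each of them to a point. On a normal \emph{projective} threefold one always has curves avoiding the singular points, and so no numerical condition can force second Chern classes to vanish. We get around this with an argument that can be phrased in the language of Bolognini and Sentinelli \cite{BS}. They consider configurations of subspaces indexed by a poset $P$, called $P$-\emph{flags}, and stratify vectors by the order ideals that their supports generate. The cycles supported on our three surfaces give a $P$-flag, for a poset with six elements. This flag collapses in cohomology but survives in the Chow groups of the surfaces (Proposition \ref{flag survives}). Each singular point confines a second Chern character to a closed incidence stratum, and together these conditions force it to vanish numerically (Theorem \ref{numerically trivial}).

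We use the elementary terminology of \cite{BS}, and the other ingredients come from elsewhere. That the flag survives is a consequence of Nori's connectivity theorem \cite{Nori}. The model for the construction is Schr\"oer's normal surface without nontrivial line bundles \cite{SchSurf}, where the obstruction lies in the Jacobians of the contracted curves; here it lies in the zero-cycles of the contracted surfaces. The strategy of combining the vanishing of Chern classes with a Bogomolov-type inequality, in order to rule out locally free resolutions, goes back to Voisin's work on non-algebraic complex tori \cite{VoisinKahler}.

Here is the plan of the article.
\begin{itemize}
\item Section \ref{sec prelim} collects what we use about $P$-flags, generic complete intersections and semistable sheaves.
\item In Section \ref{sec threefold} we choose the numerical data (Proposition \ref{numerics}) and construct $X$, together with a projective resolution $Y$.
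\item Section \ref{sec cycles} deals with one-cycles on $Y$. Those which restrict to zero on the contracted divisors are numerically trivial. In particular the smooth locus of $X$ contains no complete curve (Corollary \ref{no curves}).
\item In Section \ref{sec bundles} we bound the subsheaves of a bundle coming from $X$, prove the main theorem and derive its consequences.
\end{itemize}

\section{Notation and preliminaries}\label{sec prelim}

Our references are \cite{BS} for $P$-flags, \cite{Fulton} for intersection theory, \cite{VoisinBook} for Hodge theory and \cite{HL} for semistable sheaves.

Varieties are integral, separated and of finite type over a field. Vector bundles have finite rank. Chow groups have rational coefficients. If $G$ is an effective Cartier divisor and $z$ is a one-cycle, then $z|_G\in\CH_0(G)$ is their intersection class and $z\cdot G$ is its degree. Whenever the letters $i,j,k$ occur together, $\{i,j,k\}=\{1,2,3\}$. Symbols with a double index $ij$ are symmetric in $i$ and $j$.

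\subsection{Order ideals and $P$-flags}

Let $P$ be a finite poset. For $I\subseteq P$, let $I^\downarrow$ be the order ideal generated by $I$. Following \cite[Section~3]{BS}, a \emph{$P$-flag} in a vector space $U$ of dimension $|P|$ is a family of subspaces $(U_p)_{p\in P}$ such that $\dim\sum_{p\in I}U_p=|I^\downarrow|$ for all $I\subseteq P$. Equivalently, there is an \emph{adapted basis} $(e_p)_{p\in P}$, that is, a basis with $U_p=\spn\{e_q:q\leq p\}$.

For an order ideal $I$ we put $U_I:=\sum_{p\in I}U_p$. For $w\in U$, let $I(w)$ be the order ideal generated by the support of $w$ in an adapted basis. Then
\begin{equation}\label{eq ideals}
w\in U_I\iff I(w)\subseteq I .
\end{equation}
The level sets of $w\mapsto I(w)$ are the orbits of the incidence group of $P$, and the spaces $U_I$ are the closed strata of the \emph{incidence stratification} \cite[Section~4.1]{BS}.

\subsection{Generic complete intersections}\label{subsec generic}

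Let $W$ be a smooth projective variety over $\Qb$, with very ample line bundles $M_1,\ldots,M_r$. Let $K$ be the function field of the affine space $\Lambda:=\bigoplus_j H^0(W,M_j)$, and fix an embedding $K\subseteq\C$ over $\Qb$. For a smooth closed subvariety $W'\subseteq W$, we denote by $Z(W')\subseteq W'_K$ the common zero locus of the $r$ generic sections.

The next two facts are standard.

\begin{prop}\label{surjective}
The restriction $\CH^a(W')\to\CH^a(Z(W'))$ is surjective for all $a$.
\end{prop}
\begin{proof}
The universal zero locus in $W'\times\Lambda$ is a vector bundle over $W'$, so it has the same Chow groups as $W'$. Its generic fibre over $\Lambda$ is $Z(W')$, and every cycle on the generic fibre extends by taking closures.
\end{proof}

\begin{prop}\label{descent}
Let $Y$ be a smooth projective variety over $K$, with effective divisors $G_1,\ldots,G_t$. Let $z\in\CH_1(Y_\C)$ satisfy $z|_{G_s}=0$ for all $s$. Then there is $z'\in\CH_1(Y)$ such that $z'|_{G_s}=0$ for all $s$, and $z'\cdot D=z\cdot D$ for all $D\in\Pic(Y)$.
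\end{prop}
\begin{proof}
The cycle $z$, and the rational equivalences which trivialize its restrictions, are defined over a smooth finitely generated $K$-subalgebra of $\C$. Specialize them at a closed point, with residue field $K'$. This preserves intersection numbers. Then push forward along $Y_{K'}\to Y$ and divide by $[K':K]$.
\end{proof}

We use Nori's theorem \cite{Nori} in the form given in \cite[Theorem~8.1]{VoisinBook}.

\begin{thm}[Nori]\label{Nori}
Let $W'$ be a smooth complex projective variety of dimension $n+r$, and let $M_1,\ldots,M_r$ be sufficiently ample line bundles on $W'$. Let $T$ be a smooth quasi-projective variety with a smooth morphism to the open subset of $\bigoplus_jH^0(W',M_j)$ which parametrizes smooth complete intersections. Let $\mathcal Z_T\subseteq W'\times T$ be the induced family. Then the restriction
$$H^a(W'\times T,\Q)\to H^a(\mathcal Z_T,\Q)$$
is bijective for $a<2n$ and injective for $a=2n$.
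\end{thm}

\begin{cor}\label{injective}
Let $\dim W'=r+2$. Assume that Theorem \ref{Nori} applies to the bundles $M_j|_{W'}$, and that the maps $H^0(W,M_j)\to H^0(W',M_j)$ are surjective. If $w\in\CH^2(W')$ restricts to zero in $\CH_0(Z(W'))$, then the class of $w$ in $H^4(W'(\C),\Q)$ is zero.
\end{cor}
\begin{proof}
The pull-back of $w$ vanishes on the family $\mathcal Z_T$ over some dense open $T\subseteq\Lambda$, and we may assume that the fibres of this family are smooth. By Theorem \ref{Nori} with $n=2$, the pull-back of $w$ vanishes in $H^4(W'\times T,\Q)$. Now restrict to a point of $T$.
\end{proof}

\subsection{Semistable sheaves}

Let $Y$ be a smooth complex projective threefold and $A$ an ample divisor. On the real N\'eron--Severi space $N^1(Y)$ we consider the form $\langle\xi,\eta\rangle:=\xi\cdot\eta\cdot A$. By the Hodge index theorem it is nondegenerate, with exactly one positive direction. Semistability always refers to the slope $c_1\cdot A^2/\mathrm{rank}$.

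\begin{thm}\label{stability}
\begin{enumerate}
\item \emph{(Bogomolov, \cite[Theorem~7.3.1]{HL})} A semistable torsion-free sheaf $\cF$ of rank $r$ on $Y$ satisfies $2\ch_2(\cF)\cdot A\leq\langle c_1(\cF),c_1(\cF)\rangle/r$.
\item \emph{(Simpson, \cite[Theorem~2 and Corollary~3.10]{Simpson})} A semistable vector bundle $\cE$ on $Y$ with $c_1(\cE)\cdot A^2=0$ and $\ch_2(\cE)\cdot A=0$ is flat. In particular it is trivial if $Y$ is simply connected.
\end{enumerate}
\end{thm}

\section{The threefold}\label{sec threefold}

From now on $W:=\mathbb P^2\times\mathbb P^2\times\mathbb P^2$. The space $V:=\Pic(W)_\Q$ has as a basis the hyperplane classes $h_1,h_2,h_3$, and
$$\CH^2(W)=H^4(W(\C),\Q)=\Sym^2V.$$
We put $h:=h_1+h_2+h_3$.

\subsection{The numerical data}

For a positive integer $m$, define the very ample classes
$$H_i:=h+mh_i,\qquad L_i:=h+m(h-h_i).$$
The classes $L_1,L_2,L_3$ form a basis of $V$. Moreover
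\begin{equation}\label{eq triangle}
L_j+L_k-L_i=h+2mh_i
\end{equation}
is very ample. For $D,D',D''\in V_\R$ we write $(D,D',D''):=D\cdot D'\cdot D''\cdot H_1\cdot H_2\cdot H_3$.

\begin{dfn}
For $D\in V_\R$ and $b=(b_{12},b_{13},b_{23})\in\R^3$, let
\begin{align*}
q_m(D,b)&:=(D,D,h)-\sum_{i<j}b_{ij}^2\,(L_i,L_j,h),\\
\delta_m(D,b)&:=\sum_{i=1}^3(D-b_{ij}L_j-b_{ik}L_k,\;h_i,\;L_i).
\end{align*}
\end{dfn}

\begin{prop}\label{numerics}
If $m$ is large, the quadratic form $q_m$ is negative definite on $\ker\delta_m$.
\end{prop}
\begin{proof}
As $m\to\infty$, the trilinear form $m^{-3}(\,\cdot\,,\,\cdot\,,\,\cdot\,)$ tends to the symmetric form which equals $1$ on $(h_1,h_2,h_3)$ and vanishes whenever some $h_i$ is repeated. Also $L_i/m$ tends to $h_j+h_k$. Use the coordinates $D=\sum x_ih_i$ and $b_{ij}=y_{ij}/m$. Then $m^{-3}q_m$ and $m^{-4}\delta_m$ tend respectively to
$$q=\Bigl(\sum x_i\Bigr)^2-\sum x_i^2-3\sum y_{ij}^2,\qquad \delta=2\sum x_i-2\sum y_{ij}.$$
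On $\ker\delta$ we have $(\sum x_i)^2=(\sum y_{ij})^2\leq3\sum y_{ij}^2$, so $q\leq-\sum x_i^2$. If all $x_i$ vanish, then $q=-3\sum y_{ij}^2$. Hence $q$ is negative definite on $\ker\delta$. Since $\delta\neq0$, this condition is open in the pair $(q,\delta)$.
\end{proof}

We make the following choices, in this order.
\begin{enumerate}
\item Fix $m$ as in Proposition \ref{numerics}.
\item Fix sections $s_i\in H^0(W,L_i)$, defined over $\Qb$, whose zero loci $W_i$ are smooth and meet transversally. Put $W_{ij}:=W_i\cap W_j$.
\item Fix $d$ so large that the bundles $M_j:=dH_j$, for $j=1,2,3$, satisfy the hypotheses of Corollary \ref{injective} on each of the fivefolds $W_i$.
\end{enumerate}
With the notation of Section \ref{subsec generic}, define
$$Z:=Z(W),\qquad S_i:=Z(W_i),\qquad B_{ij}:=Z(W_{ij}),\qquad\Theta:=S_1\cap S_2\cap S_3.$$
We use the same letters after base change to $\C$.

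By the theorems of Bertini and Lefschetz, $Z$ is a smooth simply connected threefold with $\Pic(Z)=\Pic(W)$. The $S_i$ are smooth connected surfaces meeting transversally, the $B_{ij}$ are smooth connected curves, and $\Theta$ is finite and nonempty. The Lefschetz theorems also give $\Pic(W_{ij})=\Pic(W)$ and $H^4(W_i(\C),\Q)=\Sym^2V$. The intersection number of $D,D',D''$ on $Z$ is $d^3(D,D',D'')$.

\subsection{Separating and contracting the three surfaces}

Consider the ideal sheaves $J_i:=(s_i,\,s_js_k)$ on $Z$, and let $Y^\flat$ be the normalized blow-up of $J_1J_2J_3$.

\'Etale locally this is a toric modification, in which the $s_i$ are the coordinates. Its fan is the subdivision of the octant $\langle e_1,e_2,e_3\rangle$ by the three planes $v_i=v_j+v_k$. The maximal cones are
$$\sigma_i=\langle e_i,\;e_i+e_j,\;e_i+e_k\rangle\quad(i=1,2,3),\qquad\sigma_0=\langle e_1+e_2,\;e_1+e_3,\;e_2+e_3\rangle .$$
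The first three are unimodular, while $\sigma_0$ has index two and unimodular proper faces. So $Y^\flat$ is smooth, except for one point of type $\frac12(1,1,1)$ above each $p\in\Theta$. Blowing up these points amounts to adding the ray $e_1+e_2+e_3$. It gives a smooth projective threefold $Y$ and a birational morphism $\pi:Y\to Z$, both defined over $K$.

Over $\C$ we have the following prime divisors on $Y$:
\begin{itemize}
\item the strict transform $G_i$ of $S_i$, with ray $e_i$;
\item the exceptional divisor $E_{ij}$ above $B_{ij}$, with ray $e_i+e_j$;
\item for each $p\in\Theta$, a plane $E_p$ with normal bundle $\cO(-2)$, with ray $e_1+e_2+e_3$.
\end{itemize}
The divisors $G_i$, $E_{ij}$ and $E_\Theta:=\sum_pE_p$ are defined over $K$.

\begin{prop}\label{geometry}
Over $\C$ the following hold.
\begin{enumerate}
\item $Y$ is simply connected, and $\Pic(Y)$ is free on the classes $\pi^*h_i$, $E_{ij}$ and $E_p$.
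\item The divisors $G_1,G_2,G_3$ and $E_p$, $p\in\Theta$, are pairwise disjoint.
\item $\pi^*S_i=G_i+E_{ij}+E_{ik}+E_\Theta$.
\item $\pi$ maps $G_i$ isomorphically onto $S_i$. Under this isomorphism $E_{ij}$ cuts out $B_{ij}$ on $G_i$, while $E_{jk}$ is disjoint from $G_i$.
\item There are an open neighbourhood $\Omega_i\subseteq Y^\flat$ of $G_i$, disjoint from $G_j$ and $G_k$, and a proper morphism from $\Omega_i$ onto a normal affine variety $X_i$, which contracts $G_i$ to a point and is an isomorphism elsewhere.
\end{enumerate}
\end{prop}
\begin{proof}
The first statement holds because $\pi$ is a birational morphism of smooth projective varieties, with exceptional prime divisors $E_{ij}$ and $E_p$. The second and third are read off from the fan.

Let $\Omega_i$ be the chart corresponding to $\sigma_i$, on which $J_i$ is generated by $s_js_k$. Put $N:=L_j+L_k-L_i$, and let $u$ be the tautological section on the total space of $N^{-1}$ over $Z$. Then $\Omega_i$ is the smooth closed hypersurface
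$$s_i=u\,s_js_k$$
of this total space. On it, $G_i$ is defined by $u=0$, $E_{ij}$ by $s_j=0$, and $E_{ik}$ by $s_k=0$. The divisors $G_j$, $G_k$ and $E_{jk}$ do not meet $\Omega_i$. This proves the fourth statement.

By \eqref{eq triangle}, $N$ is very ample. Hence the total space of $N^{-1}$ maps properly to the affine cone over $(Z,N)$, contracting the zero section and nothing else. The Stein factorization of the restriction of this map to $\Omega_i$ gives $X_i$.
\end{proof}

\begin{dfn}\label{def X}
The complex scheme $X$ is obtained by gluing $X_1,X_2,X_3$ to $Y^\flat\setminus(G_1\cup G_2\cup G_3)$ along the open sets $\Omega_i\setminus G_i$. We denote by $f:Y\to X$ the induced morphism.
\end{dfn}

\begin{prop}\label{proper}
$X$ is a normal proper threefold with isolated singularities. The morphism $f$ contracts each $G_i$ and each $E_p$ to a point, it is an isomorphism elsewhere, and $f_*\cO_Y=\cO_X$.
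\end{prop}
\begin{proof}
By construction $X$ is integral, normal and of finite type, and $f$ is proper, surjective and birational, with the stated exceptional locus. The diagonal of $X$ is the image of the diagonal of $Y$ under the proper map $f\times f$, so it is closed. Thus $X$ is separated, and it is proper because $Y$ is. The last equality follows from normality.
\end{proof}

\section{Incidence strata of one-cycles}\label{sec cycles}

In this section we show that the contracted divisors detect every one-cycle of $Y$ which is not numerically trivial.

\subsection{A $P$-flag of quadrics}

\begin{dfn}
Let $P$ be the poset of the six quadratic monomials in $L_1,L_2,L_3$, with cover relations $L_iL_j<L_i^2$ for $i\neq j$.
\end{dfn}

The monomials form a basis of $U:=\Sym^2V$. It is adapted to the $P$-flag given by
$$U_{L_iL_j}=\Q\,L_iL_j,\qquad U_{L_i^2}=L_iV.$$
On $Z$, the first space is spanned by the curve $B_{ij}$, and the second consists of the cycles cut on $S_i$ by divisors.

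\begin{prop}\label{flag lemma}
Let $w\in\Sym^2V$ and $D_{12},D_{13},D_{23}\in V$ satisfy
\begin{equation}\label{eq system}
w=L_jD_{ij}+L_kD_{ik}\qquad\text{for }i=1,2,3.
\end{equation}
Then $w=0$ and $D_{12}=D_{13}=D_{23}=0$.
\end{prop}
\begin{proof}
Let $I_i$ be the principal order ideal generated by $L_i^2$. By \eqref{eq ideals}, the $i$-th equation gives $I(w)\subseteq I_j\cup I_k$. The intersection of these three order ideals is the set of minimal elements of $P$. So no square $L_j^2$ occurs in $w$.

In the $i$-th equation, the coefficient of $L_j^2$ is the $L_j$-coordinate of $D_{ij}$, which therefore vanishes. By symmetry the $L_i$-coordinate of $D_{ij}$ vanishes too. Hence $D_{ij}=c_kL_k$ for some $c_k\in\Q$, and the $i$-th equation becomes $w=(c_j+c_k)L_jL_k$.

Now $I(w)$ is contained in each of the three disjoint order ideals $\{L_jL_k\}$, so $w=0$. Then $c_j+c_k=0$ for all $j\neq k$, which forces $c_1=c_2=c_3=0$.
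\end{proof}

\begin{ex}
The linear independence of the $L_i$ cannot be dropped. If $L_1=L_2=L_3=L$, then \eqref{eq system} has the solution $w=2L^2$, $D_{ij}=L$.
\end{ex}

\begin{prop}\label{flag survives}
For each $i$, the restriction $\Sym^2V\to\CH_0(S_i)$ is injective.
\end{prop}
\begin{proof}
Apply Corollary \ref{injective} to $W_i$, and recall that $H^4(W_i(\C),\Q)=\Sym^2V$.
\end{proof}

\begin{oss}
By the hard Lefschetz theorem, each of the three spaces $L_iV$ maps onto $H^4(Z(\C),\Q)$. So the flag collapses in the cohomology of $Z$, and it is essential to work with rational equivalence.
\end{oss}

\subsection{Cycles which vanish on the contracted divisors}

\begin{thm}\label{numerically trivial}
Let $z\in\CH_1(Y_\C)$ satisfy $z|_{G_i}=0$ for $i=1,2,3$ and $z|_{E_p}=0$ for all $p\in\Theta$. Then $z$ is numerically trivial.
\end{thm}
\begin{proof}
We have $z\cdot E_p=0$ by hypothesis. By Proposition \ref{geometry}, it remains to show that $z\cdot\pi^*h_i=0$ and $z\cdot E_{ij}=0$. These divisors are defined over $K$. By Proposition \ref{descent}, applied to $G_1,G_2,G_3$ and $E_\Theta$, we may assume that $z$ is defined over $K$. We work over $K$ for the rest of the proof.

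Let $\zeta_{ij}\in\CH_0(B_{ij})$ be the push-forward of $z|_{E_{ij}}$. By Proposition \ref{surjective}, applied to $W$ and to $W_{ij}$, there are $w\in\Sym^2V$ and $D_{ij}\in\Pic(W_{ij})_\Q=V$ such that
$$\pi_*z=w|_Z,\qquad\zeta_{ij}=D_{ij}|_{B_{ij}}.$$

Intersect $z$ with $\pi^*S_i=G_i+E_{ij}+E_{ik}+E_\Theta$ and push the result forward to $S_i$. The terms coming from $G_i$ and $E_\Theta$ vanish. The projection formula \cite[Proposition~2.3]{Fulton} gives
$$w|_{S_i}=\zeta_{ij}+\zeta_{ik}\qquad\text{in }\CH_0(S_i).$$
The curve $B_{ij}$ is a divisor of class $L_j$ on $S_i$. So the right-hand side is the restriction of $L_jD_{ij}+L_kD_{ik}$ to $S_i$.

By Proposition \ref{flag survives}, the equations \eqref{eq system} hold in $\Sym^2V$. By Proposition \ref{flag lemma}, $w=0$ and $D_{ij}=0$. Therefore $z\cdot\pi^*h_i=\pi_*z\cdot h_i=0$ and $z\cdot E_{ij}=\deg\zeta_{ij}=0$.
\end{proof}

From now on we work over $\C$.

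\begin{cor}\label{ch2}
For every vector bundle $\cE$ on $X$, the class $\ch_2(f^*\cE)$ is numerically trivial.
\end{cor}
\begin{proof}
The bundle $f^*\cE$ is trivial on each $G_i$ and each $E_p$, because $f$ maps these divisors to points.
\end{proof}

\begin{cor}\label{no curves}
Every complete curve in $X$ passes through one of the points $f(G_i)$, $f(E_p)$. These points are singular, so the smooth locus of $X$ contains no complete curve.
\end{cor}
\begin{proof}
A curve avoiding these points would lift to a curve of $Y$ disjoint from all $G_i$ and $E_p$. That curve would be numerically trivial, which is impossible on a projective variety.

The points $f(E_p)$ are quotient singularities. The surface $G_i$ has ample canonical class by adjunction, so it is not ruled. Since every exceptional divisor over a smooth point is ruled, $f(G_i)$ is singular.
\end{proof}

\section{Vector bundles on the threefold}\label{sec bundles}

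The vanishing of $\ch_2$ does not by itself make a bundle trivial, since positive and negative contributions of its Harder--Narasimhan factors could cancel. The choice of $m$ rules this out.

\subsection{Subsheaves and a polarization}

\begin{dfn}
The linear form $\delta$ on $N^1(Y)$ is defined by
$$\delta(\xi):=\sum_{i=1}^3\xi\cdot\pi^*h_i\cdot G_i.$$
\end{dfn}

\begin{prop}\label{subsheaves}
Let $\cE$ be a vector bundle on $X$ and let $\cF\subseteq f^*\cE$ be a saturated subsheaf. Then $\delta(c_1(\cF))\leq0$ and $\delta(c_1(f^*\cE))=0$.
\end{prop}
\begin{proof}
Let $r$ be the rank of $\cF$. Since $\cF$ is a subbundle outside a closed subset of codimension two, the Pl\"ucker map $\det\cF\to\bigwedge^rf^*\cE$ does not vanish identically on $G_i$. The target is trivial on $G_i$. So some Pl\"ucker coordinate is a nonzero section of $(\det\cF)^{-1}|_{G_i}$. As $\pi^*h_i$ is nef, we get $c_1(\cF)\cdot\pi^*h_i\cdot G_i\leq0$.

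The second claim holds because $\det f^*\cE$ is trivial on each $G_i$.
\end{proof}

\begin{prop}\label{polarization}
There is an ample divisor $A$ on $Y$ such that $\delta(A)>0$ and the form $\xi\mapsto\xi^2\cdot A$ is negative definite on $\ker\delta$.
\end{prop}
\begin{proof}
Write $\xi=\pi^*D-\sum b_{ij}E_{ij}+\sum c_pE_p$. By Proposition \ref{geometry}, the restriction of $\xi$ to $G_i\simeq S_i$ is $D-b_{ij}L_j-b_{ik}L_k$. Hence
$$\delta(\xi)=d^3\,\delta_m(D,b).$$
A general member of $|h|$ on $Z$ avoids $\Theta$ and is transversal to the curves $B_{ij}$. Its preimage in $Y$ is its blow-up at the points where it meets these curves. Hence
$$\xi^2\cdot\pi^*h=d^3\,q_m(D,b).$$
By Proposition \ref{numerics}, the form $\xi^2\cdot\pi^*h$ is negative semidefinite on $\ker\delta$, and it vanishes there only on the span of the $E_p$.

Let $A_0$ be any ample divisor on $Y$. The planes $E_p$ are disjoint and have normal bundle $\cO(-2)$. So the form $\xi^2\cdot A_0$ is negative definite on their span.

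We claim that $A:=n\,\pi^*h+A_0$ has the required definiteness for some $n\geq 1$. Otherwise there are vectors $\xi_n\in\ker\delta$, of norm one for a fixed norm, with
$$n\,\xi_n^2\cdot\pi^*h+\xi_n^2\cdot A_0\geq0.$$
Then $\xi_n^2\cdot A_0\geq0$. A limit point $\xi\neq0$ of the sequence satisfies both $\xi^2\cdot\pi^*h\geq0$ and $\xi^2\cdot A_0\geq0$, which is a contradiction.

Finally $\delta(A)>0$, because $A$ is ample and each $\pi^*h_i\cdot G_i$ is a nonzero effective curve class.
\end{proof}

\subsection{Triviality of vector bundles}

\begin{thm}\label{main}
Every vector bundle on the normal proper threefold $X$ is trivial.
\end{thm}
\begin{proof}
Take $A$ as in Proposition \ref{polarization}. Put $\langle\xi,\eta\rangle:=\xi\cdot\eta\cdot A$ and $\mu(\xi):=\langle A,\xi\rangle$. Let $\alpha\in N^1(Y)$ be the class with $\delta=\langle\alpha,\cdot\,\rangle$. The form has one positive direction and is negative definite on $\alpha^\perp$. Therefore $\langle\alpha,\alpha\rangle>0$. Moreover $\langle\alpha,A\rangle=\delta(A)>0$, and
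$$\lambda:=\langle\alpha,A\rangle^2-\langle\alpha,\alpha\rangle\langle A,A\rangle\geq0.$$
For any $\xi$, the Gram determinant of $\alpha,A,\xi$ is nonnegative: either these vectors are dependent, or they span a space of signature $(1,2)$. Expanding the determinant and dropping the term $-\langle A,A\rangle\delta(\xi)^2$, we obtain
\begin{equation}\label{eq gram}
\lambda\,\langle\xi,\xi\rangle\leq2\langle\alpha,A\rangle\,\delta(\xi)\,\mu(\xi)-\langle\alpha,\alpha\rangle\,\mu(\xi)^2 .
\end{equation}

Let $\cE$ be a nonzero vector bundle on $X$, and let
$$0=\cF_0\subset\cF_1\subset\cdots\subset\cF_\ell=f^*\cE$$
be the Harder--Narasimhan filtration of $f^*\cE$. Let $r_t$ be the rank of $\cF_t/\cF_{t-1}$, and put $\xi_t:=c_1(\cF_t/\cF_{t-1})/r_t$ and $\mu_t:=\mu(\xi_t)$. Thus $\mu_1>\cdots>\mu_\ell$.

Corollary \ref{ch2} and the Bogomolov inequality give
\begin{equation}\label{eq bog}
0=2\ch_2(f^*\cE)\cdot A\leq\sum_{t=1}^\ell r_t\langle\xi_t,\xi_t\rangle.
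\end{equation}
The subsheaves $\cF_t$ are saturated. Summation by parts and Proposition \ref{subsheaves} give
\begin{equation}\label{eq abel}
\sum_{t=1}^\ell r_t\,\delta(\xi_t)\,\mu_t=\sum_{t=1}^{\ell-1}\delta(c_1(\cF_t))\,(\mu_t-\mu_{t+1})\leq0 .
\end{equation}
Apply \eqref{eq gram} to each $\xi_t$, multiply by $r_t$ and add. By \eqref{eq bog} and \eqref{eq abel},
$$0\leq-\langle\alpha,\alpha\rangle\sum_{t=1}^\ell r_t\,\mu_t^2 .$$
Hence $\ell=1$ and $\mu_1=0$. In other words, $f^*\cE$ is semistable and $c_1(f^*\cE)\cdot A^2=0$.

Since also $\ch_2(f^*\cE)\cdot A=0$ and $Y$ is simply connected, $f^*\cE$ is trivial by Theorem \ref{stability}. Finally $\cE\simeq f_*f^*\cE$ is trivial, because $f_*\cO_Y=\cO_X$.
\end{proof}

\subsection{The resolution property and the Brauer group}

\begin{cor}\label{cor resolution}
There is a normal proper complex variety of dimension $n$ without the resolution property if and only if $n\geq3$.
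\end{cor}
\begin{proof}
The ideal sheaf of a point of $X$ has no nonzero global section, so it is not a quotient of a trivial bundle. By Theorem \ref{main}, $X$ lacks the resolution property. This property passes to closed subschemes, so $X\times\mathbb P^{n-3}$ lacks it too. For $n\leq2$ the property holds by \cite{SV}.
\end{proof}

\begin{cor}
The map from the Grothendieck group of vector bundles on $X$ to that of perfect complexes is not surjective.
\end{cor}
\begin{proof}
The image consists of the multiples of $[\cO_X]$. The structure sheaf of a smooth point is perfect, with rank $0$ and Euler characteristic $1$, so its class is not such a multiple.
\end{proof}

Let $\Br(X)$ be the Brauer group of Azumaya algebras on $X$.

\begin{cor}\label{cor Brauer}
We have $\Br(X)=0$, while $H^2_{\text{\emph{\'et}}}(X,\Gm)$ contains an element of order two.
\end{cor}
\begin{proof}
An Azumaya algebra $\mathcal A$ is trivial as a vector bundle. So $\mathcal A\simeq H^0(X,\mathcal A)\otimes\cO_X$ as an algebra, and $H^0(X,\mathcal A)$ is isomorphic to any fibre of $\mathcal A$, which is a matrix algebra. Hence $\Br(X)=0$.

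Fix $p\in\Theta$ and put $x:=f(E_p)$. Trivialize the bundles $L_i$ near $p$, and let $g:=s_1s_2/s_3$. Reading orders of vanishing from the fan, we see that $g$ has divisor $2f(E_{12})$ on a small neighbourhood $O$ of $x$, and that it has order $1$ along $E_p$. Since this order is odd, the Weil divisor $f(E_{12})$ is not Cartier at $x$. We may assume that $O\setminus\{x\}$ is smooth. Then $f(E_{12})$ defines a line bundle $\mathcal L$ on $O\setminus\{x\}$, with trivial square, which does not extend to a line bundle on $O$.

Consider the Mayer--Vietoris sequence
$$\Pic(X\setminus\{x\})\oplus\Pic(O)\longrightarrow\Pic(O\setminus\{x\})\stackrel{\partial}{\longrightarrow}H^2_{\text{\'et}}(X,\Gm).$$
It suffices to show that $\partial\mathcal L\neq0$. Otherwise $\mathcal L$ is the restriction of $\mathcal M\otimes\mathcal N$, with $\mathcal M\in\Pic(X\setminus\{x\})$ and $\mathcal N\in\Pic(O)$. Then $\mathcal M^2$ glues with $\mathcal N^{-2}$ to a line bundle on $X$, so $\mathcal M^2$ is trivial by Theorem \ref{main}.

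The group $\Pic(X\setminus\{x\})$ injects into $\Pic(Y\setminus E_p)=\Pic(Y)/\mathbb ZE_p$, which is torsion-free by Proposition \ref{geometry}. Hence $\mathcal M$ is trivial. So $\mathcal L$ extends to $\mathcal N$, a contradiction.
\end{proof}

The construction uses transcendental parameters in an essential way. The Bloch--Beilinson conjectures predict that Proposition \ref{flag survives} fails when the surfaces are defined over $\Qb$. Our method therefore leaves the following problem open.

\begin{que}
Does every normal proper threefold over $\Qb$, or over $\overline{\mathbb F}_p$, have the resolution property?
\end{que}

\begin{thebibliography}{99}

\bibitem{torsors} \emph{Azumaya algebras on Abelian torsors}, preprint, arXiv:2612.35676 (2026).

\bibitem{BS} D. Bolognini and P. Sentinelli, \emph{P-flag spaces and incidence stratifications}, Selecta Math. (N.S.) 27 (2021).

\bibitem{Cristancho} S. Cristancho, \emph{Toric vector bundles with trivial Chern class and flag decorations}, preprint, arXiv:2609.17898 (2026).

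\bibitem{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. 123 (2001).

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Gross} P. Gross, \emph{The resolution property of algebraic surfaces}, Compos. Math. 148 (2012).

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{MS} S. Mathur and S. Schr\"oer, \emph{The resolution property holds away from codimension three}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem{Nori} M. V. Nori, \emph{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993).

\bibitem{Payne} S. Payne, \emph{Toric vector bundles, branched covers of fans, and the resolution property}, J. Algebraic Geom. 18 (2009).

\bibitem{PS} M. Perling and S. Schr\"oer, \emph{Vector bundles on proper toric 3-folds and certain other schemes}, Trans. Amer. Math. Soc. 369 (2017).

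\bibitem{SchSurf} S. Schr\"oer, \emph{On non-projective normal surfaces}, Manuscripta Math. 100 (1999).

\bibitem{SchBr} S. Schr\"oer, \emph{There are enough Azumaya algebras on surfaces}, Math. Ann. 321 (2001).

\bibitem{SV} S. Schr\"oer and G. Vezzosi, \emph{Existence of vector bundles and global resolutions for singular surfaces}, Compos. Math. 140 (2004).

\bibitem{Simpson} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. Inst. Hautes \'Etudes Sci. 75 (1992).

\bibitem{Totaro} B. Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. 577 (2004).

\bibitem{VoisinKahler} C. Voisin, \emph{A counterexample to the Hodge conjecture extended to K\"ahler varieties}, Int. Math. Res. Not. (2002).

\bibitem{VoisinBook} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
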